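\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}
\newtheorem*{theorem}{Theorem}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\mm}{\mathfrak m}
\newcommand{\cl}{\mathcal C}

\begin{document}

\title{A non-perturbative proof that the phase transition of two-dimensional $\phi^4$ theory is second order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We analyze symmetry breaking in continuum $\phi^4$ theory in two dimensions, starting from the theory in a periodic box. We prove that the mass gap closes at the same coupling at which the vacuum expectation value appears, that this expectation value rises continuously from zero, and that there is no latent heat. We also prove that the mass vanishes no faster than a power. The exponent $\nu$, if it exists, satisfies $121/240\le\nu\le3$, which excludes the mean-field value. The Ising values of the exponents are not established. [PACS numbers: 05.50.+q, 11.10.Kk, 11.30.Qc]
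\end{abstract}

\section{Introduction}

Marrero, Roura and Lee \cite{MRL} studied two-dimensional $\phi^4$ theory by simulating the modes of a periodic box. They fitted the mass and the vacuum expectation value to separate power laws,
\[
m\propto(\lambda_c^m-\lambda)^\nu,\qquad \av\phi\propto(\lambda-\lambda_c^{\av\phi})^\beta .
\]
Both critical couplings came out near $\lambda/4!=2.5\mu^2$, and the exponents were compatible with the Ising values $\nu=1$, $\beta=\frac18$. Hamiltonian truncation, tensor networks and lattice simulations have since refined the location of the transition \cite{num}. The most precise estimate we know is $\lambda_c/4!=2.774925(13)\mu^2$ \cite{Oku}.

Such fits presuppose a continuous transition, and much less has been proved. The broken phase exists \cite{GJS}. The mass decreases continuously to zero in the symmetric phase, with $\nu\ge\frac12$ \cite{GJ74,MR}. At fixed lattice spacing the two critical couplings agree \cite{ABF,PV}, and in three or more dimensions the lattice expectation value vanishes at the critical point \cite{GPPS}. The last result uses the infrared bound, which gives no decay in two dimensions. The two-dimensional lattice case is Open Problem~1 of \cite{GPPS}. For the two-dimensional continuum theory we know of no earlier proof that $\lambda_c^m=\lambda_c^{\av\phi}$, that $\av\phi$ does not jump, that $\nu$ is finite, or that $\nu\ne\frac12$. Here we prove all four statements.

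The argument rests on two estimates. The first says that the two-point function at distance $r$ is H\"older continuous in the coupling, with a constant polynomial in $r$. We derive it from a diagram expansion analogous to double random currents \cite{Aiz,GPPS}. The proof adapts the fluctuation argument of Aizenman, Kesten and Newman \cite{AKN}, which Hutchcroft \cite{Hut} applied to Ising currents, and Cerf's passage from neighboring to distant points \cite{Cerf}.\footnote{Related estimates for the three-dimensional Ising model appear in \cite{3d}.} Our bounds lose only powers of the logarithm of the cutoff, and for this reason they survive the continuum limit. The second estimate is a differential inequality which forces correlations in the symmetric phase to decay within a polynomial distance. Its use of Ginibre's inequality follows the work of Lebowitz and Pfister on surface tension \cite{LP}. The two estimates are linked by the convexity of the two-point function in $\ln r$.

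We begin with the theory in a periodic box and the standard results we need. We then construct the diagram expansion, remove both cutoffs, and derive the differential inequality. The main theorem is stated and proved in Section~\ref{sec:res}.

\section{Periodic fields}

The potential of \cite{MRL} is $\frac12\mu^2\phi^2+\frac\lambda{4!}{:}\phi^4{:}$, normal ordered at mass $\mu$. We choose units with $\lambda/4!=1$ and normal order at mass $1$ instead. Up to a constant the potential becomes $\frac12\sigma\phi^2+{:}\phi^4{:}$, where
\begin{equation}
\sigma=\frac1g-\frac3\pi\ln g,\qquad g=\frac{\lambda}{4!\,\mu^2}.\label{sigma}
\end{equation}
This is a decreasing diffeomorphism from $g\in(0,\infty)$ onto $\mathbb R$.

We work in a periodic square of integer side $L$, on a lattice of small spacing $a=2^{-k}\le1/L$. We write $\int$ for $a^2\sum$ and set $b=\ln(1/a)$. The action is
\begin{equation}
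\int\Big[\tfrac12(\nabla\phi)^2+\tfrac12(\sigma_a+W)\phi^2+\phi^4-h\phi\Big],\qquad \sigma_a=\sigma-12c_a ,
\end{equation}
where $c_a=O(b)$ is the unit-mass tadpole of the infinite lattice. The auxiliary potential $W(x)\ge0$ vanishes and the source $0\le h\le1$ is constant unless we say otherwise. We define
\[
M(x)=\av{\phi_x},\qquad G(x,y)=\av{\phi_x\phi_y},\qquad G^T(x,y)=G(x,y)-M(x)M(y),
\]
and $G(x)=G(0,x)$. Parameters are displayed as indices when needed. Throughout, $\sigma$ lies in a fixed large bounded interval. The constants $c,C>0$ depend only on this interval and may change from line to line.

Nelson's stability bound \cite{GRS,GJbook} gives $|\ln Z|\le CL^2$ uniformly in $a$, where $Z$ is normalized by the free partition function. By convexity in $\sigma$ and $h$ there is a constant $\kappa\ge1$ with
\begin{equation}
M\le C,\qquad \sigma_a+12\av{\phi_x^2}\le\kappa-1,\qquad \av{\phi_x^{2k}}\le C_kb^k.\label{apriori}
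\end{equation}
The last bound uses the Gaussian inequality for even moments.

For two independent copies of the field put $t=(\phi_1+\phi_2)/\sqrt2$ and $q=(\phi_1-\phi_2)/\sqrt2$. We use the following classical inequalities, valid for any $W$ and any $h(x)\ge0$ \cite{GJbook,FFS}.
\begin{itemize}
\item Monomials in $\phi$ have non-negative expectations and covariances (Griffiths). Their expectations therefore decrease when $W$ is raised, $h$ is lowered, or bonds are cut, and (\ref{apriori}) persists under these changes.
\item Monomials in $t$ and $q$ satisfy $0\le\av{t^Aq^B}\le\av{t^A}\av{q^B}$ (Ginibre, Lebowitz).
\item The connected three-point function is non-positive (GHS).
\end{itemize}
They imply
\begin{gather}
\int G^T(x,y)h(y)\,dy\le M(x),\label{ghs}\\
\av{\phi_x\phi_y;\phi_z^2}+\av{\phi_x\phi_y;\phi_z}\le Cb\,[G^T(x,z)+G^T(y,z)].\label{leb}
\end{gather}
At $h=0$ the equation of motion and $\av{\phi_x^3\phi_y}\le3\av{\phi_x^2}\av{\phi_x\phi_y}$ give
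\begin{equation}
(-\Delta+\kappa-1+W)\,G_W(\cdot,y)\ge\delta_y .\label{super}
\end{equation}

We also need the Simon--Lieb inequality \cite{SL,FFS}. Suppose $\av\cdot'$ is obtained by deleting a term $\frac12\sum J_{uw}\phi_u\phi_w$, with $J$ symmetric and $J_{uw}\ge0$, from the exponent of the weight. Then
\begin{equation}
\av{\phi_x\phi_y}\le\av{\phi_x\phi_y}'+\sum_{u,w}\av{\phi_x\phi_u}'J_{uw}\av{\phi_w\phi_y}.\label{sl}
\end{equation}
Diagonal entries of $J$ describe a change of $W$. The source may be treated as a coupling to an extra spin of value $\pm1$, which may also play the role of $x$ or $y$.\footnote{For Ising spins, split each coupling into a kept and a deleted bond and stop the backbone of \cite{Aiz} at its first deleted bond. The approximation of \cite{SG}, in which a mass term is a pair coupling inside a block, transfers the result to $\phi^4$.}

Given $|\phi|$, the signs of $\phi$ form an Ising ferromagnet, so $\phi_x\phi_z$ has non-negative conditional expectation. The Griffiths and Schwarz inequalities then give
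\begin{equation}
G(x,y)G(y,z)\le\av{\phi_x\phi_z\phi_y^2}\le\av{\phi_x\phi_z}^{1/2}\av{\phi_x\phi_z\phi_y^4}^{1/2}\le Cb^2G(x,z)^{1/2}.\label{glue}
\end{equation}
In the same way $G(x,y)M(y)\le Cb^2M(x)^{1/2}$.

Let $\hat p^2$ be the symbol of $-\Delta$, and let $D=(-\Delta+\kappa)^{-1}$. We have
\[
(\hat p^2+\kappa)^{-1}\le\hat G(p)\le\hat p^{-2}.
\]
The upper bound is the infrared bound \cite{FSS}. The lower one follows from integration by parts in a Fourier mode and the Schwarz inequality, since the mean second derivative of the action is at most $\hat p^2+\kappa$. Thus $G-D$ is positive definite, is bounded at the origin, and has Fourier transform $O(|p|^{-4})$. Hence $G-D$ is bounded and Lipschitz, uniformly in $a$ and $L$.

The usual convergence proof for the lattice approximation \cite{GRS} comes with a rate. There is a constant $N$ such that the continuum function $G^L$ satisfies
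\begin{equation}
|G^{L,a}(x)-G^L(x)|\le C/L\qquad(a\le L^{-N},\ |x|\ge1),\label{rate}
\end{equation}
and the same holds for $\av{{:}\phi^2{:}}$. To see this, build the free fields of spacings $a$ and $a/2$ from the same Fourier coefficients and extend them as step functions. Their covariances and cross covariance are $O(b)$ pointwise, and by Parseval's identity they differ in $L^2$ by $O(L^Ca^{1/2})$. So the two interactions differ by a quartic polynomial of Gaussian $L^2$ norm $O(L^Ca^\theta)$, for some $\theta>0$. By hypercontractivity this difference exceeds $a^{\theta/2}$ with probability at most $C\exp(-cL^{-C}a^{-\theta/4})$. The interacting densities have $L^4$ norms at most $e^{CL^2}$, so this event is negligible for large $N$. Smeared two-point functions therefore agree up to a power of $a$. The Lipschitz bound removes the smearing, and summing over dyadic spacings gives (\ref{rate}).

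Finally, weak coupling is massive. For a large fixed $\sigma_*$ and $h=0$,
\begin{equation}
\int e^{|x|}G_{\sigma_*}(x)\,dx\le C\label{weak}
\end{equation}
uniformly in $a$ and $L$.\footnote{This is the bootstrap of \cite{BFSo}, carried out in the periodic box. The first skeleton inequality gives $G\le D_\mu+96D_\mu*G^3*G$, where $D_\mu$ is the free propagator at the original normal-ordering mass. For large $\mu$, continuity in the quartic coupling closes this inequality in the norm $\sup e^{2|x|}|G(x)|/(1+\ln_+|x|^{-1})$.}

\section{Cluster diagrams}

With $\ell=\frac12(\phi_1^2+\phi_2^2)$, the interaction of two copies can be written as
\begin{equation}
\phi_1^4+\phi_2^4=6\ell^2-V,\qquad V=t^4+q^4=\tfrac12\phi_1^4+\tfrac12\phi_2^4+3\phi_1^2\phi_2^2 .\label{split}
\end{equation}
We keep $U(\ell)=(\sigma_a-1+W)\ell+6\ell^2$ in the exponent and expand $\exp\int(V+\sqrt2ht)$. The series converges absolutely because $0\le V\le4\ell^2$.

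To each term we apply the random-walk representation of the unit-mass free field \cite{walk}. It expresses the Gaussian average of $\phi_{x_1}\cdots\phi_{x_{2n}}F(\phi^2/2)$ as a sum over pairings. Each pair is joined by a continuous-time walk, there is an independent Poisson gas of loops, and $F$ is evaluated on the total occupation time per unit area of the walks and loops.

The result is a positive measure on Feynman diagrams whose lines are walks. A diagram consists of four-valent vertices, one-valent vertices produced by $h$ (\emph{leaves}), external points and closed loops. We call its connected components as an abstract graph \emph{clusters}. Thus two walks which merely visit the same site are not connected. A cluster containing a leaf is \emph{rooted}. We write $\ell_\cl$ for the occupation density of a cluster $\cl$, and $\ell_*$ for the sum of $\ell_\cl$ over rooted clusters.

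In the $t,q$ basis each cluster has a single color, and rooted clusters have color $t$. Let $\mm_S$ be the measure on uncolored diagrams with external points $S$ defined as follows. Besides the walk measures and symmetry factors, it has a factor $24$ for each vertex, $\sqrt2h$ for each leaf, $2$ for each cluster without leaves or external points, and an overall factor $Z^{-2}e^{-\int U(\ell)}$. Then $\mm=\mm_\emptyset$ is a probability measure. The expectation $\av{t^Aq^B}$ is the $\mm_{A\cup B}$-weight of the event that no cluster meeting $B$ contains a leaf or a point of $A$. In particular
\begin{equation}
\mm_x[1]=\sqrt2M(x),\qquad \mm_{xy}[x,y\text{ lie in one unrooted cluster}]=G^T(x,y).\label{id1}
\end{equation}
Inserting $\phi_1\phi_2=\frac12(t^2-q^2)$ counts $t$-occupation minus $q$-occupation. Clusters whose color is free cancel, so
\begin{gather}
\mm[\ell_*(z)]=M(z)^2,\qquad \mm_x[\ell_*(z)]=\sqrt2\,G(x,z)M(z),\label{id2}\\
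\mm_{xy}[\ell_{\cl(x)}(z)]=G(x,z)G(z,y)\quad\text{if }h=0.\label{id3}
\end{gather}
Here $\cl(x)$ is the cluster of the external point $x$. These identities hold for every $W$.

The weight factorizes over clusters except for $U$, and
\[
U(\ell+\ell_\cl)=U(\ell)+U(\ell_\cl)+12\ell_\cl\ell .
\]
Removing a cluster $\cl$ therefore leaves the same model with $W$ raised by $12\ell_\cl$. We mark the quantities of that model with the index $\cl$. For $F\ge0$,
\begin{equation}
\mm_{S\cup S'}\Big[\sum_\cl F(\cl,\text{rest})\Big]=\mm_S\Big[\sum_\cl\mm_{S'}^\cl[F(\cl,\cdot)]\Big],\label{remove}
\end{equation}
where the sums run over clusters whose set of external points is exactly $S$. When two distinct clusters are involved we may remove either one first. We call this \emph{exchanging} them. Inside $\mm_x[\cdot]$ or $\mm_{xy}[\cdot]$, an unsummed $\cl$ always means $\cl(x)$.

For $W=0$ and $h>0$ define
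\[
B(x,y)=\mm_{xy}[\cl(x)\ne\cl(y)]=\sqrt2\,\mm_x[M_\cl(y)]\le2M^2 .
\]
We have $\av{\phi_x\phi_y;\phi_u}=\av{(t_xq_y+q_xt_y)q_u}/\sqrt2$ and $\av{t_xq_yq_u}=\mm_x[G^T_\cl(y,u)]$. Integrating over $u$ and using (\ref{ghs}) gives
\begin{equation}
h\,\partial_hG(x,y)\le B(x,y).\label{dh}
\end{equation}
We first bound $B$ at coincident points.

\begin{lemma}\label{l:contact}
$B(z,z)\le Cb^{1/2}h^{1/8}$.
\end{lemma}

\begin{proof}
Let $Y=\mm[\sum\ell_\cl(z)\ell_{\cl'}(z)]$, summed over ordered pairs of distinct rooted clusters. By the Schwarz inequality, $B(z,z)^2\le2\sqrt2M\,\mm_z[M_\cl(z)^2]$. Using (\ref{id2}), an exchange, and the Schwarz inequality again, we find
\[
\mm_z[M_\cl(z)^2]=\sqrt2\,\mm\Big[\sum_{\cl\text{ rooted}}\ell_\cl(z)M_\cl(z)\Big]\le\sqrt2MY^{1/2}.
\]
Thus $B(z,z)\le2MY^{1/4}$, and it suffices to show that $Y\le Cb^2h^{1/2}$.

The sum over colorings of a diagram is a contraction of vertex tensors, so it is independent of the basis. We may therefore generate $\mm$ from the last form of $V$ in (\ref{split}), with lines colored $1$ and $2$. Open each mixed vertex into one line of each color, and record a \emph{link} between the two lines. This leaves two one-color diagrams $\Gamma_1,\Gamma_2$, with occupation densities $\ell_1,\ell_2$.

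By the Markov property of the walks and the Palm formula for the loops, inserting $\phi_i(z)^2$ and joining the two ends is the same as marking a point on a line of color $i$ with weight $2\ell_i(z)$. Moreover, links do not change $\ell$. Hence, given $\Gamma_1$ and $\Gamma_2$, the links form a Poisson process with density $12\ell_1\ell_2$. The total intensity $I_{\rm tot}=12\int\ell_1\ell_2$ has mean $3L^2\av{\phi^2}^2\le Cb^2L^2$. The mean number of leaves is $2hML^2$.

Fix $\Gamma_1$ and $\Gamma_2$. For a set $X$ of their components, let $n(X)$ be the number of links with at least one end in $X$, and $I(X)$ the intensity of such links. Let $X_*$ be the union of the rooted clusters, and $\mathcal Y$ the intensity of possible links between distinct rooted clusters. Such a possible link is counted twice in $\sum I(\cl)$, while each actual link lies in one cluster. Therefore
\begin{equation}
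\mathcal Y=\sum_{\cl\text{ rooted}}[I(\cl)-n(\cl)]-[I(X_*)-n(X_*)].\label{akn}
\end{equation}

We can explore the cluster of a leaf by revealing, one component at a time, all links at the components already reached. Parametrized by the revealed intensity $\tau$, the number of revealed links is a unit-rate Poisson process $\pi(\tau)$. Exploring from all leaves at once shows, by optional stopping, that the last bracket in (\ref{akn}) has mean zero. Exploring from one leaf gives
\[
I(\cl)-n(\cl)\le\epsilon I(\cl)+T,\qquad T=\sup_{\tau\ge0}\,[(1-\epsilon)\tau-\pi(\tau)],
\]
for $0<\epsilon<1$. Since $\exp(2\epsilon[(1-\epsilon)\tau-\pi(\tau)])$ is a supermartingale, $T$ has mean at most $1/(2\epsilon)$. We bound the sum of $T$ over clusters by its sum over leaves, and use $\sum I(\cl)\le2I_{\rm tot}$. This gives
\[
\mm[\mathcal Y]\le CL^2(\epsilon b^2+h/\epsilon).
\]
The colors $1$ and $2$ can be interchanged independently in each cluster, so $\mm[\mathcal Y]=3L^2Y$. Now take $\epsilon=\frac12h^{1/2}$.
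\end{proof}

We next separate the two points.

\begin{lemma}\label{l:sep}
If $|x-y|\le r$ and $1\le r\le L/100$, then $B(x,y)\le(rb)^Ch^{1/16}$.
\end{lemma}

\begin{proof}
Let $\Lambda$ be the square of half-side $40r$ centered at $x$. We write $G^Q$ for the two-point function at $h=0$ with $\phi=0$ outside $Q$. We first show that we may assume
\begin{equation}
G^\Lambda(x,y)\ge(rb)^{-C}.\label{dir}
\end{equation}

Let $Q$ be a square centered at $x$, of half-side $n\in[2,r]$. Deleting the source and the bonds leaving $Q$ in (\ref{sl}) gives
\[
M\le Cbr^2h+M\Phi,\qquad \Phi=\sum_{u\in Q,\ w\notin Q,\ u\sim w}G^Q(x,u).
\]
If $\Phi<\frac12$ for some such $Q$, then $M\le Cbr^2h$, and the lemma follows from $B\le2M^2$. So assume that $\Phi\ge\frac12$ for all of them.

In $Q\setminus\{x\}$ the equation of motion gives $-\Delta G^Q(x,\cdot)\le CbG^Q(x,\cdot)$. Multiply by a smooth cutoff which equals $1$ near $\partial Q$ and vanishes at depth greater than $1$, and sum by parts. This bounds $\Phi$ by $Cb$ times the integral of $G^Q(x,\cdot)$ over the boundary layer of unit width. Some point $z$ in this layer thus has $G^Q(x,z)\ge c/(rb)$. By symmetry $z$ can be taken next to any chosen side.

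Reflect $Q$ in the line through $z$ parallel to that side, and apply (\ref{glue}) in $\Lambda$. We obtain a bound of the form (\ref{dir}) for a displacement along the chosen axis whose length is within $3$ of $2n$. At most one horizontal and one vertical step of this kind lead from $x$ to within distance $6$ of $y$. For the remaining step, (\ref{super}) bounds $G^\Lambda$ below by the Dirichlet Green function of $-\Delta+\kappa$, which is at least $c$. Two more applications of (\ref{glue}) give (\ref{dir}).

Now let $\cl=\cl(x)$, and let $W'$ equal $12\ell_\cl$ outside $\Lambda$ and zero inside. Since $G_{W'}\ge G^\Lambda$, the bound following (\ref{glue}) gives
\[
M_\cl(y)\le M_{W'}(y)\le(rb)^CM_{W'}(x)^{1/2}.
\]
Inequality (\ref{sl}), started at the extra spin, gives
\[
M_{W'}(x)\le M_\cl(x)+Cb\int_\Lambda\ell_\cl(z)M_\cl(z)\,dz .
\]
An exchange and (\ref{id2}) give
\[
\mm_x[\ell_\cl(z)M_\cl(z)]\le\mm_z[G_\cl(x,z)M_\cl(z)]\le CbB(z,z).
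\]
Combining these with the Schwarz inequality yields $B(x,y)\le(rb)^CB(0,0)^{1/2}$. Lemma~\ref{l:contact} completes the proof.
\end{proof}

Integrating (\ref{dh}) gives $G_{\sigma,h}(x)-G_{\sigma,0}(x)\le(rb)^Ch^{1/16}$ for $|x|\le r$. By (\ref{ghs}) and (\ref{leb}), $|\partial_\sigma G_{\sigma,h}|\le Cb/h$. We can therefore compare $\sigma$ with $\sigma+s$ at the source $\max(h,s^{16/17})$, and obtain
\begin{equation}
0\le G_{\sigma,h}(x)-G_{\sigma+s,0}(x)\le(rb)^C(h+s)^{1/17}\qquad(0\le h,s\le1).\label{holdlat}
\end{equation}

\section{The $\phi^4_2$ phase transition}

We now remove both cutoffs. By (\ref{rate}) we may take $b=O(\ln L)$, so a polynomial rate of convergence in $L$ is enough.

\begin{lemma}\label{l:limit}
The limit $G=\lim_{L\to\infty}G^L$ exists. For $r=|x|\ge1$ and $0\le h,s\le1$,
\begin{gather}
|G(x)-G^L(x)|\le Cr^CL^{-1/35},\label{vol}\\
0\le G_{\sigma,h}(x)-G_{\sigma+s,0}(x)\le Cr^C(h+s)^{1/18}.\label{hold}
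\end{gather}
The same bounds, with $r=1$, hold for $\av{{:}\phi^2{:}}$.
\end{lemma}

\begin{proof}
We may assume that $L$ is large and $r\le L/100$. Consider two periodic boxes with sides in $[L,2L]$, the same spacing $a\asymp(2L)^{-N}$, and a source $h>0$. In the first box choose a square $\Lambda$ of side $\lfloor L/2\rfloor$, and let $F$ be the set of points within distance $1$ of $\partial\Lambda$.

On $F$, raise $W$ linearly from $0$ to $b^4$ while lowering the source to $0$. We follow the average of $G(y,y+x)$ over $y$ in the concentric square of half the side. By (\ref{ghs}), $\int_{\Lambda\setminus F}G^T(z,y)\,dy\le C/h$ throughout. Since $F$ has area $O(L)$, (\ref{leb}) shows that the average changes by at most $Cb^5/(hL)$.

Next cut the bonds crossing $\partial\Lambda$. In the cut model, $(-\Delta+\frac12b^4)G'(y,\cdot)\le0$ on $F$, and $G'\le Cb$ everywhere. The maximum principle gives $G'(y,u)\le Cbe^{-cb^2}$ at the ends $u$ of the $O(L/a)$ cut bonds. By (\ref{sl}), cutting changes $G(y,y+x)$ by $O(1/L)$.

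By Griffiths' inequality the cut model inside $\Lambda$ has smaller correlations than the second periodic box. Interchanging the two boxes, we conclude that their two-point functions differ by at most $Cb^5/(hL)$. For $h<L^{-1/2}$ we first raise the source to $L^{-1/2}$, using (\ref{holdlat}). In all cases the difference is at most $(rb)^CL^{-1/34}$. Applying (\ref{rate}) and summing over dyadic sizes proves (\ref{vol}). Then (\ref{hold}) follows from (\ref{holdlat}) with $L\asymp(h+s)^{-2}$. The case $x=0$ gives the statement about $\av{{:}\phi^2{:}}$.
\end{proof}

From now on $h=0$ unless it is displayed. Every weak limit point of the periodic measures is Euclidean invariant \cite[Theorem 1 and Remark 4]{Duch}, and it inherits reflection positivity.\footnote{Normal ordering with respect to the periodic propagator, as in \cite{Duch}, shifts $\sigma$ by an amount exponentially small in $L$. By Lemma~\ref{l:limit} this does not affect $G$.} So $G$ has a K\"all\'en--Lehmann representation \cite{GJbook},
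\begin{equation}
G(r)=G(\infty)+\frac1{2\pi}\int_{(0,\infty)}K_0(\omega r)\,\rho(d\omega).\label{kl}
\end{equation}
The positive measure $\rho$ has mass at most $1$, because $G\le D+C$. Since $K_0$ is decreasing and $(r\partial_r)^2K_0(\omega r)=\omega^2r^2K_0(\omega r)$, the function $G$ is decreasing and \emph{convex in $\ln r$}.

The vacuum expectation value, the mass and the susceptibility are
\[
v=\lim_{h\downarrow0}\lim_{L\to\infty}\lim_{a\to0}M,\qquad m=-\lim_{r\to\infty}\frac{\ln G(r)}r,\qquad\chi=\int G .
\]
By (\ref{ghs}), $G_h-M^2$ is non-negative with average at most $C/(hr^2)$ over a disc of radius $r$. Together with Lemma~\ref{l:limit}, this shows that the limit defining $v$ exists and that
\begin{equation}
v^2=G(\infty).\label{v}
\end{equation}
We set $\sigma_c=\inf\{\sigma:v(\sigma)=0\}$. By (\ref{weak}), $\sigma_c\le\sigma_*$. Also $\sigma_c>-\infty$, because the broken phase exists \cite{GJS} and the pressure is independent of the boundary conditions \cite{GRS}.

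The next lemma relates the dependence of $G$ on the coupling to its dependence on distance.

\begin{lemma}\label{l:diff}
For $R\ge3$, in the sense of integrals over intervals of $\sigma$,
\begin{equation}
-\partial_\sigma\ln G(2R)\ge c\int_1^R[G(r)-G(R)]\,dr.\label{diff}
\end{equation}
\end{lemma}

\begin{proof}
We start on the lattice. Fix $x=(2R,0)$ and define
\[
A(z,y)=\av{t_0t_zq_yq_x}=\mm_{0z}[G_\cl(y,x)]\ge0,\qquad\bar A(u)=\int A(z,z+u)\,dz .
\]
Expanding in $\phi_1$ and $\phi_2$ gives $\bar A(0)=-\partial_\sigma G(x)$ and
\begin{equation}
A(z,y)\ge A(z,y)-A(y,z)=G(z)G(y-x)-G(y)G(z-x).\label{gin}
\end{equation}
An exchange and (\ref{id3}) give
\begin{equation}
\mm_{0z}[\ell_\cl(y)G_\cl(y,x)]=\mm_{yx}[G_\cl(0,y)G_\cl(y,z)]\le G(y-z)A(y,y).\label{exch}
\end{equation}
Applying (\ref{super}) to $G_\cl$ and integrating over $z$, we obtain\footnote{This inequality can also be derived from the monotonicity of Ursell functions \cite{CJN}.}
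\[
(-\Delta+\kappa)\bar A(u)+12G(u)\bar A(0)\ge\bar A(u).
\]
Integrate it against $D(u)$. Since $\int DG\le C$ and $D(u)\ge c$ for $|u|\le3$, we get $\bar A(0)\ge c\int_{|u|\le3}\bar A(u)\,du$. With (\ref{gin}) this becomes
\[
-\partial_\sigma\ln G(x)\ge\frac c{G(x)}\int_{|u|\le3}\!du\int dz\,\big[G(z)G(z+u-x)-G(z+u)G(z-x)\big]_+ .
\]
After integration in $\sigma$, Fatou's lemma carries this inequality to the infinite-volume continuum theory.

There we restrict $z$ and $u$ to the cone of half-angle $\pi/6$ about the direction of $x$, with $|z|\le R$ and $2\le|u|\le3$. Then $|z+u|\ge|z|+1$ and $|z+u-x|\le|z-x|\le2R$. The bracket is therefore at least $G(2R)[G(|z|)-G(|z|+1)]$. Finally,
\[
\int_0^Rr[G(r)-G(r+1)]\,dr=\int_0^R\Big[\int_\tau^{\tau+1}\!G-\int_R^{R+1}\!G\Big]d\tau\ge\int_1^R[G(r)-G(R)]\,dr.\qedhere
\]
\end{proof}

We also need cutoff-independent forms of Simon's criterion \cite{SL} and of the Aizenman--Graham inequality \cite{AG}.

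\begin{lemma}\label{l:simon}
There are $c_0,r_0>0$ with the following property. If $rG(r)<c_0$ for some $r\ge r_0$, then
\begin{equation}
\int e^{|x|/2r}G(x)\,dx\le C\int_{|x|\le2r}G(x)\,dx.\label{simon}
\end{equation}
This holds in every lattice box with $L\ge r^C$ and $a\le L^{-N}$, and hence in the limit. In particular $m\ge1/(2r)$. Moreover, on any interval where $m>0$, we have in integrated form
\begin{equation}
\Big(1+12\int G^2\Big)^{-1}\le\partial_\sigma\chi^{-1}\le1.\label{ag}
\end{equation}
\end{lemma}

\begin{proof}
In such a box, (\ref{rate}) and (\ref{vol}) give $G(y)\le2c_0/r$ for $r\le|y|\le2r$. We may assume $\sigma\le\sigma_*$. Let $W$ equal $\sigma_*-\sigma$ for $|z|>2r$ and zero elsewhere, and put $k(z)=G_W(0,z)W(z)$. Two applications of (\ref{sl}) give
\[
G\le G_W(0,\cdot)+k*G,\qquad G_W(0,z)\le G_{\sigma_*}(z)+C\int_{|y|\le2r}G_{\sigma_*}(z-y)G(y)\,dy .
\]
By (\ref{weak}),
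\[
\int e^{|z|/2r}k(z)\,dz\le Ce^{-r}+C\int_{|y|\le2r}G(y)e^{-(2r-|y|)/2}dy\le C(c_0+r^2e^{-r/2}).
\]
This is at most $\frac12$ for suitable $c_0$ and $r_0$. The left side of (\ref{simon}) is finite in the box, so it is at most $2\int e^{|z|/2r}G_W(0,z)\,dz$. The bound on $G_W$ and $G\ge D$ now give (\ref{simon}).

For (\ref{ag}), note that on the lattice $-\partial_\sigma\chi=\iint\mm_{0z}[G_\cl(0,x)]\,dx\,dz\le\chi^2$. By (\ref{sl}),
\[
G(0,x)\le G_\cl(0,x)+12\int G(y)\ell_\cl(y)G_\cl(y,x)\,dy .
\]
Apply $\iint\mm_{0z}[\cdot]\,dx\,dz$ and use the equality in (\ref{exch}), this time with $G_\cl(0,y)\le G(y)$. The result is $\chi^2\le(1+12\int G^2)(-\partial_\sigma\chi)$. Where $m>0$, the bounds (\ref{simon}) and $G\le D+C$ allow us to pass to the limit in $\chi$ and $\int G^2$.
\end{proof}

\section{Results}\label{sec:res}

By (\ref{sigma}), $\sigma_c$ corresponds to a unique coupling $\lambda_c$ at fixed $\mu$. The symmetric phase $\lambda<\lambda_c$ is $\sigma>\sigma_c$, and $s=|\sigma-\sigma_c|$ is comparable to $|\lambda-\lambda_c|$ near the transition.

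\begin{theorem}
The infinite-volume continuum $\phi^4_2$ theory has the following properties, for some constants $c,C>0$, all small $s>0$ and all large $r$.
\begin{enumerate}
\item[(i)] There is a single critical coupling: $m>0$ exactly when $\sigma>\sigma_c$, and $v>0$ exactly when $\sigma<\sigma_c$.
\item[(ii)] The transition is continuous. We have $v(\sigma_c)=m(\sigma_c)=0$ and
\[
v(\sigma_c-s)\le\frac C{|\ln s|^{c}},\qquad \frac cr\le G_{\sigma_c}(r)\le\frac C{(\ln r)^{c}}.
\]
The expectation $\av{{:}\phi^2{:}}$ is locally H\"older continuous in $\sigma$ with exponent $\frac1{18}$, so there is no latent heat.
\item[(iii)] The mass and the susceptibility satisfy
\[
\frac{c\,s^3}{|\ln s|^3}\le m(\sigma_c+s)\le s^{1/2},\qquad\frac1s\le\chi(\sigma_c+s)\le\frac{C|\ln s|^3}{s^3}.
\]
\item[(iv)] There are arbitrarily small $s$ with $m(\sigma_c+s)<s^{121/240}$.
\end{enumerate}
\end{theorem}

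The bounds $m\le s^{1/2}$, $\chi\ge1/s$ and $G_{\sigma_c}\ge c/r$ are the classical ones \cite{GJ74,MR,SL}, and we include them for comparison.

\begin{proof}
\emph{Decay in the symmetric phase.} We first show that
\begin{equation}
G_{\sigma_c+s}(r)\le C\,\frac{\ln(2+sr)}{sr}\qquad(0<s\le1,\ r\ge1).\label{decay}
\end{equation}
Put $u_k(\sigma)=G_\sigma(2^k)$. By convexity in $\ln r$, the differences $u_k-u_{k+1}$ decrease with $k$. Restricting the integral in (\ref{diff}) to $r\le R/2$ therefore gives
\[
-\partial_\sigma\ln u_k\ge c\,2^k(u_k-u_{k+1})\qquad(k\ge3).
\]
Fix $j\ge3$. For $k\ge j$ define
\[
\sigma_k=\sigma_c+\tfrac s2\big(1+2^{-(k-j)/2}\big),\qquad d_k=u_k(\sigma_k)-u_{k+1}(\sigma_{k+1}).
\]
Suppose $d_k>0$. By monotonicity in $\sigma$, we have $u_k-u_{k+1}\ge d_k$ and $d_k\le u_k\le C$ on $[\sigma_{k+1},\sigma_k]$. Integration gives $\ln(C/d_k)\ge cn_kd_k$, where $n_k=s2^{(k+j)/2}$. Hence $d_k\le C\ln(2+n_k)/n_k$, and this also holds if $d_k\le0$. By (\ref{v}), $u_k(\sigma_k)\le u_k(\sigma_c+s/2)\to0$. Summing over $k\ge j$ proves (\ref{decay}) at $r=2^j$, and the general case follows from monotonicity and boundedness.

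\emph{The mass gap.} Suppose that $m(\sigma_c+s)=0$ for some $s\in(0,1]$. For $\sigma\in[\sigma_c+s/2,\sigma_c+s]$, Lemma~\ref{l:simon} and (\ref{decay}) then give
\[
c_0/r\le G_\sigma(r)\le C_s\,r^{-1}\ln r\qquad(r\ge r_0).
\]
For large $R$, the range $r_0\le r\le\sqrt R$ contributes at least $\frac14c_0\ln R$ to the integral in (\ref{diff}). Integrating in $\sigma$ gives $G_{\sigma_c+s}(2R)\le C_sR^{-1-cs}\ln R$, which contradicts the lower bound. So $m>0$ for all $\sigma>\sigma_c$.

If $rG_{\sigma_c}(r)<c_0$ for some $r\ge r_0$, then by (\ref{hold}) the same holds slightly below $\sigma_c$. Lemma~\ref{l:simon} would make $v$ vanish there, contrary to the definition of $\sigma_c$. Thus $G_{\sigma_c}(r)\ge c_0/r$ and $m(\sigma_c)=0$. By (\ref{hold}) and Fatou's lemma, $\chi\to\infty$ as $\sigma\downarrow\sigma_c$.

\emph{Continuity.} Let $r=2^k$, $f_k=G_{\sigma_c}(r)$ and $\tilde G=G_{\sigma_c+s}$, where $s=r^{-P}$. For a sufficiently large fixed $P$, (\ref{hold}) shows that $\tilde G$ and $G_{\sigma_c}$ differ by at most $C/r$ at the distances $r/2$ and $r$. By (\ref{decay}), $\tilde G(r^{2P})\le C/r$. There are fewer than $2Pk$ doublings between $r$ and $r^{2P}$, so convexity in $\ln r$ gives
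\[
\tilde G(r)-\tilde G(r^{2P})\le2Pk\,[\tilde G(r/2)-\tilde G(r)].
\]
It follows that $f_k\le2Pk(f_{k-1}-f_k)+Ck2^{-k}$, or
\[
\Big(1+\frac1{2Pk}\Big)f_k\le f_{k-1}+C2^{-k}.
\]
The product $\Pi_k=\prod_{j\le k}(1+\frac1{2Pj})$ is comparable to $k^{1/(2P)}$, and the last inequality shows that $\Pi_kf_k$ is bounded. This proves the upper bound on $G_{\sigma_c}$, and hence $v(\sigma_c)=0$. By (\ref{v}) and (\ref{hold}),
\[
v(\sigma_c-s)^2\le G_{\sigma_c}(r)+Cr^Cs^{1/18}.
\]
Taking $r$ to be a small power of $1/s$ gives the bound on $v$. The statement about $\av{{:}\phi^2{:}}$ is part of Lemma~\ref{l:limit}. This completes (i) and (ii).

\emph{Power laws.} The upper bound in (\ref{ag}) and the divergence of $\chi$ give $\chi(\sigma_c+s)\ge1/s$. By (\ref{kl}), $\chi\le m^{-2}$, so $m\le s^{1/2}$.

For $\sigma\in[\sigma_c+s/2,\sigma_c+s]$, split $\int G^2$ at the radius $R=(2+\chi)^2/s$. By (\ref{decay}) and $G\le D+C$, the inner part is at most $Cs^{-2}\ln^3(2+\chi)$. The outer part is at most $G(R)\chi\le C$. The lower bound in (\ref{ag}) becomes
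\[
-\chi^{-2}\ln^3(2+\chi)\,\partial_\sigma\chi\ge cs^2 .
\]
Integration over the interval gives $\chi^{-1}\ln^3(2+\chi)\ge cs^3$ at $\sigma_c+s$, which is the upper bound on $\chi$. Since $G(r)\le\chi/(\pi r^2)$, Lemma~\ref{l:simon} applies at $r=\chi/c_0$ and gives $m\ge c/\chi$. This proves (iii).

\emph{Failure of mean-field behavior.} Suppose that $m(\sigma_c+s)\ge s^{121/240}$ for all small $s$. By (\ref{kl}), $G(r)\le G(1)e^{-m(r-1)}$ for $r\ge1$. So Lemma~\ref{l:simon} applies at $\sigma_c+s$ with $r=s^{-61/120}$. Take a lattice box in which $L$ and $1/a$ are sufficiently large fixed powers of $1/s$, so that $b=O(|\ln s|)$. In this box $\chi(\sigma_c+s)\le Cs^{-61/60}$.

By (\ref{dh}) and Lemma~\ref{l:contact}, $-\partial_\sigma M=\frac12\partial_h\av{\phi^2}\le Cbh^{-7/8}$. By GHS, $M(\sigma_c+s,h)\le h\chi(\sigma_c+s)$. With $h=s^{16/15}$ we find
\[
M(\sigma_c,h)\le Chs^{-61/60}+Cbsh^{-7/8}\le Cs^{1/20}.
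\]
Average the inequality $G_{\sigma_c,0}\le M^2+G^T_{\sigma_c,h}$ over the annulus $1\le|x|\le1/s$. Using (\ref{ghs}), (\ref{rate}) and (\ref{vol}), we obtain in the limiting theory
\[
G_{\sigma_c}(1/s)\le Cs^{1/10}+Cs^2/h\le Cs^{1/10}.
\]
This holds for all small $s$, so $G_{\sigma_c}(x)\le C|x|^{-1/10}$ for $|x|\ge1$. Inserting this bound in (\ref{simon}) gives
\[
\chi(\sigma_c+s)\le Cr^{19/10}=Cs^{-1159/1200},
\]
which contradicts $\chi\ge1/s$. This proves (iv).
\end{proof}

In the notation of \cite{MRL}, the theorem gives
\begin{equation}
\lambda_c^m=\lambda_c^{\av\phi},\qquad\lim_{\lambda\downarrow\lambda_c}\av\phi=0,\qquad\frac{121}{240}\le\limsup_{\lambda\uparrow\lambda_c}\frac{\ln m}{\ln(\lambda_c-\lambda)}\le3 .
\end{equation}
The limit superior equals $\nu$ whenever that exponent exists. The range contains the Ising value $\nu=1$ and the estimate $\nu=1.3\pm0.2\pm0.1$ of \cite{MRL}. It excludes both the mean-field value and an essential singularity of the Kosterlitz--Thouless type.

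\section{Summary}

We have shown that continuum $\phi^4$ theory in two dimensions passes from its massive phase to its broken phase at a single coupling, through a second-order transition. The agreement between the two critical couplings observed in \cite{MRL} is therefore exact. The mass lies between two powers of $\lambda_c-\lambda$ and does not follow the mean-field law. The proof uses neither numerical input nor the assumption of universality.

We have not improved the numerical value of $\lambda_c$, and we have not proved $\nu=1$ or $\beta=\frac18$. Our upper bound on $\av\phi$ is logarithmic, so even $\beta>0$ does not follow. The logarithm arises because (\ref{hold}) compares the critical and near-critical theories only out to a small power of the correlation length. A natural next step is to extend this comparison to a fixed fraction of that length.

\end{document}
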